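# Parabolic comets and knots in the three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a nonempty open set of positive masses, every type of knot is the path of one body in a periodic solution of the Newtonian three-body problem. These solutions have no collisions and are periodic in the inertial frame. The masses do not depend on the knot. We use close encounters of a comet with a planet, separated by almost parabolic excursions.

**keywords:** three-body problem, knotted orbits, second species solutions, parabolic motions, closed braids

**Contents**

1. Introduction
2. Chains of Kepler arcs
3. Positive masses
4. Variations and periodic solutions
5. Long trivial knots
6. Proof of the theorem

## 1. Introduction

Kepler's first law describes all the periodic orbits of two bodies. No such description is available for three bodies, and one asks instead which topological types occur.

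In the plane, a periodic solution without collisions defines a braid. Following Moore [Moo], Montgomery asked whether every braid arises in this way, see [Mon]. Moeckel and Montgomery [MM] proved this for three nearly equal masses, with solutions that are periodic up to a rotation.

In space the path of a single body can be knotted, and the corresponding question is whether every knot occurs. Buck [Bu] found approximate solutions on knotted curves, with a number of bodies tending to infinity. Calleja, García-Azpeitia, Lessard and Mireles James [CGLM] proved with computer assistance the existence of torus knot choreographies, among them a trefoil with five bodies. Ghrist [Gh] showed that some three-dimensional flows contain all links, but the path of a body is only a projection of an orbit in a much larger phase space. As far as we know, the question was open for three bodies, even with masses depending on the knot.

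We answer it with fixed masses. All knots and links are tame.

**Theorem 16.** *There is a nonempty open set of positive masses with the following property. Every knot is the path of the third body in infinitely many collision-free periodic solutions of the three-body problem, all of the same energy. Every link is the union of the paths of the third body in finitely many such solutions.*

The three bodies are a Sun, a light planet and a lighter comet. Our solutions are of Poincaré's second species: they follow Kepler arcs joined at close encounters. Bolotin and MacKay [BM] constructed nonplanar solutions of this kind in the restricted problem, using arcs between opposite nodes as we do. Bolotin and Negrini [BN] treated the full planar problem, with periodicity up to a rotation. Guardia, Lamas and Seara [GLS] combined encounters with parabolic motions in the planar restricted problem. We prove the estimates that we need.

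A long excursion allows the phase of the other two bodies to be adjusted freely. This idea goes back to Sitnikov and Alekseev, see [Mos]. Here it lets us treat the energies of the excursions as free real parameters, and these decide the crossings. Koseleff and Pecker [KP] similarly use a large integer to decide the crossings of a billiard knot.

Section 2 describes a closed chain of parabolas, and section 3 continues it to positive masses. In section 4 we show that suitable first variations of this chain are tangent to true periodic solutions. In section 5 we find variations that give very long trivial knots. In section 6 we wind an arbitrary braid around one of them.

## 2. Chains of Kepler arcs

### 2.1 Notation

Let $x_0,x_1,x_2$ be the positions of the Sun, the planet and the comet. The centre of mass is at the origin, and $m_0+m_1+m_2=1$. We put
$$q=x_1-x_0,\qquad x=\frac{x_2}{m_0+m_1},\qquad \mu=m_1+m_2,\qquad \nu=\frac{(m_0+m_1)^2m_2}{m_0m_1}.$$
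Thus $q$ and $x$ are the Jacobi vectors, and $\nu$ is close to $m_2/m_1$.

Let $v=\dot x$, $r=|x|$ and $u=1/r$. Let $\varphi$ be the longitude of $x$ and $b$ the sine of its latitude. Off the vertical axis we use the coordinates $\varphi$ and
$$Z=u+2b+ib .$$

The osculating conic of the comet is given by
$$E=\tfrac12|v|^2-u,\qquad G=x\times v,\qquad A=v\times G-x/r .$$
Our conics have $G_z>0$ and $A\neq0$. On such a conic $u=(1+A\cdot x/r)/|G|^2$, so $Z$ is a smooth function of $\varphi$, even where $u$ vanishes. Let $\varpi$ be the longitude of $-A$. We call the point of longitude $\varpi$ the *apex*. The quantities $(G,\varpi,E)$ are local coordinates on the space of conics.

Let $E_q$ be the Kepler energy of $q$, and $\mathbf e$ the horizontal part of its eccentricity vector. Up to a constant factor, the total energy and angular momentum are
$$H=E_q+\nu E+O(\mu u^3),\qquad \mathbf L=q\times\dot q+\nu G. \tag{1}$$
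The error term is a smooth multiple of $\mu u^3$ as long as $r>|q|$. We always impose
$$H=-\tfrac12,\qquad \mathbf L=(1+\nu\gamma)\,e_z, \tag{2}$$
where $\gamma$ is a parameter.

### 2.2 Collisions

For $\mu=0$ we consider two independent Kepler motions with elastic collisions. A *collision* consists of a point $q=x$ and of incoming and outgoing velocities such that
$$\dot q^++\nu v^+=\dot q^-+\nu v^-,\qquad |U^+|=|U^-|,\qquad\text{where } U^\pm=v^\pm-\dot q^\pm .$$
We have $\mathbf e^+-\mathbf e^-=\nu K$ with $K$ smooth. For $\nu=0$ and $\Delta v=v^+-v^-$, the vector $K$ is the horizontal part of
$$(q\cdot\Delta v)\,\dot q+(q\cdot\dot q)\,\Delta v-2(\dot q\cdot\Delta v)\,q . \tag{3}$$

The vector $\mathbf L$ is vertical when $q$ and $\dot q^\pm+\nu v^\pm$ are horizontal. For $\nu=0$, this condition and $H=-1/2$ say that the planet moves on a horizontal ellipse of semi-major axis $1$. We take it counterclockwise and nearly circular. By the implicit function theorem, for small $\nu$ such a collision is a smooth function of $\nu$, its longitude $\theta$, and $U^\pm,\mathbf e^-$.

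Put $\mathbf e^\pm=\nu f^\pm$. Then $f^+=f^-+K$ and $\gamma$ are smooth functions of $(\theta,U^\pm,f^-,\nu)$, including at $\nu=0$. Indeed, $(q\times\dot q)_z=1-\nu E+O(\nu^2)$. At $\nu=0$ the planet is on the unit circle, and on both sides of the collision
$$\gamma=G_z-E=\tfrac12\bigl(3-|U^\pm|^2\bigr). \tag{4}$$
We may therefore use as coordinates $\gamma$ and the seven variables
$$\xi=\bigl(\theta,\ U^-/|U^-|,\ U^+/|U^+|,\ f^-\bigr),$$
the vectors being written in the frame $(e_r,e_\varphi,e_z)$ of the collision.

A *chain* is a sequence of collisions with the same $\gamma$, such that $(G,\varpi,f)$ has the same value after each collision as before the next one. These are the six *matching equations*. By (1) or (4), they imply that $E$ matches too. No condition is put on the times of flight.

### 2.3 The basic chain

Let $n\ge17$ be odd, and put
$$\alpha=\pi/n,\qquad \Theta=\pi+\alpha,\qquad g=\sqrt2\,\sin(\alpha/4).$$
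For $\mu=\nu=0$ we use two kinds of parabolic arcs, both with $G_z=g$. Each leaves the unit circle, passes through its apex at infinity, and returns to the circle.

* An *arch* has $|G|=1$ and joins two opposite points through the upper half-space. It satisfies $u=1-\kappa b$, with $\kappa=(1-g^2)^{-1/2}<2$.
* A *hop* is horizontal. It satisfies $u=(1-\cos\psi)/g^2$, where $\psi=\varphi-\varpi$ and $|\psi|\le\alpha/2$.

In the *basic chain*, arch $l$ covers the longitudes $|\varphi-l\Theta|\le\pi/2$, and hop $l$ joins it to arch $l+1$. The chain closes after $n$ arches, and its $2n$ corners form a regular polygon. Seen from the origin it resembles the petal projections of [A].

At the beginning of an arch,
$$U^-=\bigl(-\sqrt{2-g^2},\,g-1,\,0\bigr),\qquad U^+=\bigl(1,\,g-1,\,\sqrt{1-g^2}\bigr). \tag{5}$$
These vectors are linearly independent, and $d(\operatorname{Re}Z)$ is positive on both. The function $\operatorname{Re}Z$ increases from the apex of a hop to the apex of the next arch.

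A *variation* is a solution of the linearized matching equations. Its *controls* are $c_l=(a_l,h_l)$, where $a_l=\delta\theta$ at the beginning of arch $l$, and $h_l=\delta E$ on this arch.

**Lemma 1.** *Let $\mu=\nu=0$. The variation of the comet's arcs is determined by $\delta\gamma$ and the controls, which are arbitrary.*

*(a) Both ends of arch $l$ turn by $a_l$. Along it, $\delta u+\kappa\,\delta b=-b\,\delta\kappa$, where $\delta\kappa=C_1h_l+C_2\,\delta\gamma$ and $C_1>0$.*

*(b) Hop $l$ stays horizontal. If $\delta\gamma=0$, then along it*
$$\delta u=-\delta E\,\bigl(2g^{-3}(1-\cos\psi)+\cos\psi\bigr)-g^{-2}\,\delta\varpi\,\sin\psi, \tag{6}$$
*where $\delta E$ and $\delta\varpi$ are positive multiples of $a_{l+1}-a_l$ and $a_{l+1}+a_l$ respectively. If $a_l=a_{l+1}=0$ and $\delta\gamma>0$, then $\delta E<0$.*

*Proof.* If an inclined conic meets the unit circle twice, the two points are its nodes. Then $|G|=1$ and $A$ is orthogonal to the line of nodes. These relations also hold to first order. The node, $E$ and $G_z=E+\gamma$ determine the conic, and $\kappa^2=(1+2E)/(1-G_z^2)$. This gives (a).

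The ends of a hop are not collinear with the origin, so its plane is fixed. Differentiating $u=(1-|A|\cos\psi)/g^2$ gives
$$\delta u=-2g^{-3}(1-\cos\psi)(\delta E+\delta\gamma)-\delta E\cos\psi-g^{-2}\delta\varpi\sin\psi .$$
At each end $\delta u=-u'\,\delta\theta$. The sum and the difference of these two equations give (b). □

The next lemma expresses that the comet makes the orbit of the planet precess.

**Lemma 2.** *Let $n$ be large and $\mu=\nu=0$. Give the planet's orbit an infinitesimal eccentricity $\varepsilon\ne0$. Suppose that the arcs of the comet remain parabolic and still match, and that their variations, in the frames turned by $l\Theta$, are combinations of $e^{\pm il\Theta}$. Then the sum of the $2n$ vectors $K$ has a nonzero variation.*

*Proof.* We work to first order and measure $\theta$ from the perihelion, so that $r=1-\varepsilon\cos\theta$ at the collisions.

As $E$ does not jump, $\dot q\cdot\Delta v=0$. Hence $G_z$ jumps by $-D\varepsilon\sin\theta$, where $D=1+\sqrt{2-g^2}$ is the unperturbed jump of the radial velocity. The jumps at the two ends of an arch cancel. So $\delta g$ is the same on all hops, and it vanishes because its mean is zero.

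The half of a hop that ends at distance $r$ subtends the angle $2\arcsin(g/\sqrt{2r})$. Thus $a_{l+1}-a_l=O(\alpha\varepsilon)$. Since $|e^{i\Theta}-1|>1$, we get $a_l=O(\alpha\varepsilon)$.

On an arch, $2/|G|^2$ is the sum of the values of $1/r$ at the ends. So $|G|$ remains $1$, and so does the radial speed $(2/r-1/r^2)^{1/2}$ at the ends. On a hop the radial speed is $(2/r-g^2/r^2)^{1/2}$. Therefore
$$\Delta v_r=D+D'\varepsilon\cos\theta,\qquad D'=(1-g^2)/\sqrt{2-g^2}.$$
In complex notation, (3) becomes $K=\Delta v_r\,e^{i\theta}(i+2\varepsilon\sin\theta)$. The mean of its variation over the regular $2n$-gon is
$$i\varepsilon\bigl(D+D'/2+O(\alpha)\bigr)\neq0 .\qquad\square$$

From now on $n$ is fixed.

## 3. Positive masses

We say that a property holds *for small masses* if, for every sufficiently small $\nu_1>0$, it holds for all $(\mu,\nu)$ near $(0,\nu_1)$ with $\mu>0$. Limits in the masses are taken in the same order: first $\mu\to0$, then $\nu\to0$.

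### 3.1 Close encounters

Let $X$ be the centre of mass of the planet and the comet, relative to the Sun, and let $y=x_2-x_1$. Near a collision,
$$\ddot X=F_1(X,y),\qquad \ddot y=-\mu\,y/|y|^3+F_2(X,y),$$
where $F_1,F_2$ are smooth, also in the masses. For $\mu=0$ these are the two Kepler motions.

Take any collision close to a corner of the basic chain, without imposing (2). Let $Y$ be the hyperbolic solution of $Y''=-Y/|Y|^3$ with $Y'(\pm\infty)=U^\pm$ and pericentre at time $0$. The corresponding *encounter* is the solution with initial conditions
$$X=q,\qquad \dot X=\frac{\dot q^\pm+\nu v^\pm}{1+\nu},\qquad y=\mu Y(0),\qquad \dot y=Y'(0).$$
Let $\partial$ denote a derivative with respect to the collision.

**Lemma 3.** *Write $y=\mu Y(t/\mu)+z$. There are $t_0$ and $C$, independent of the masses, such that for $|t|\le t_0$*
$$|y|\ge(\mu+|t|)/C,\qquad |\dot z|+|\partial\dot z|\le C|t|,\qquad |\ddot X|+|\partial\ddot X|\le C .$$
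*As $\mu\to0$, positions and velocities converge to those of the Kepler motions issued from the collision, together with their derivatives $\partial$, locally uniformly in $t\neq0$.*

*Proof.* Let $t\geq0$. The explicit formulas for the hyperbola give $|Y(\tau)|\ge c(1+|\tau|)$ and $|\partial Y(\tau)|\le C(1+|\tau|)$. They also give $Y'\to U^\pm$ and $\partial Y'\to\partial U^\pm$ as $\tau\to\pm\infty$.

As long as $|z|\le c(\mu+t)/2$, we have
$$|\ddot z|\le C\mu(\mu+t)^{-3}|z|+C .$$
Now $|z(t)|\le t\sup_{[0,t]}|\dot z|$ and $\int_0^\infty\mu(\mu+t)^{-2}dt=1$. Gronwall's lemma gives $|\dot z|\le Ct$, so the assumed bound persists up to a fixed time $t_0$.

Since $|z|\le Ct^2$, differentiating the equations gives
$$|\partial\ddot z|+|\partial\ddot X|\le C\mu(\mu+t)^{-3}|\partial z|+C\bigl(1+|\partial z|+|\partial X|\bigr).$$
The same argument proves the remaining bounds.

At $t=\sqrt\mu$ the state therefore converges, in $C^1$ with respect to the collision, to the outgoing state. From then on the singular term and its derivative are $O(\mu/t^2)$, with integral $O(\sqrt\mu)$. The convergence follows. □

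In particular $H$ and $\mathbf L$ converge in $C^1$. For small masses the encounters satisfying (2) thus have the coordinates $(\gamma,\xi)$, and a rotation about the vertical axis changes only $\theta$.

### 3.2 Long excursions

Let $I$ denote coordinates on the pair of osculating conics, and $\lambda$ the mean longitude of the planet. We start at a fixed longitude $\varphi_0$, a little after an encounter, from a state $p$.

The perturbing accelerations of $x$ and $q$ are smooth multiples of $\mu u^4$ and $\mu u^3$. Also $\dot\varphi=G_zu^2/(1-b^2)$. With $\varphi$ as independent variable, the equations take the form
$$I'=\mu u\,R(\varphi,I,\lambda),\qquad \lambda'=u^{-2}\omega(\varphi,I)+\mu u\,R_0(\varphi,I,\lambda). \tag{7}$$
Here $u=u(\varphi,I)$, all the functions are smooth up to $u=0$, and $\omega>0$. As the conic is osculating, $Z'=\partial_\varphi Z(\varphi,I)$.

We follow the solution until its *end*, where either $u'=0<u$ (an aphelion) or $u$ tends to $0$. We denote the final value of $I$ by $I^\infty$, and extend $I$ by this constant.

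**Lemma 4.** *(a) $I^\infty$ is continuous in $p$. We have $I-I(\varphi_0)=O(\mu)$ and $I-I^\infty=O(u^{3/2})$. The end is an aphelion if and only if $E^\infty<0$.*

*(b) If $E^\infty(p_*)=0$, the map $p\mapsto I(\cdot)$ is differentiable at $p_*$ for the uniform norm. Its derivative differs from that of $I(\varphi_0)$ by $O(\mu)$.*

*(c) If $p\to p_*$ with $E^\infty<0$, the total increase of $\lambda$ is equivalent to $C|E^\infty|^{-3/2}$, with $C>0$.*

*Proof.* (a) By (7), $I$ changes by $O(\mu)$. The end is therefore near the apex, where $u''\ge c>0$. By convexity, the longitude remaining before the end is $O(\sqrt u)$. This gives $I-I^\infty=O(u^{3/2})$, and continuity at the solutions that escape. At an aphelion, continuity follows from $u''>0$. The limiting conic is an ellipse exactly in this second case.

(b) Let $\bar R$ be the mean of $R$ in $\lambda$. Take the solutions with zero mean of
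$$\omega\,\partial_\lambda\chi_1=\bar R-R,\qquad \omega\,\partial_\lambda\chi_2=-3\chi_1\,\partial_\varphi u .$$
Then $J=I+\mu(u^3\chi_1+u^4\chi_2)$ satisfies $J'=\mu u\bar R+\mu u^3R_1$, with $R_1$ smooth.

Consider a unit variation of $p$, and put $\Lambda=u^3\delta\lambda$. We have
$$\delta J-\delta I=O(\mu)\bigl(u^2|\delta I|+|\Lambda|\bigr),\qquad \delta J'=O(\mu)\bigl(|\delta I|+|\Lambda|\bigr),$$
$$\Lambda'=3(u'/u)\,\Lambda+O\bigl(|\delta I|+|\Lambda|\bigr).$$
Since $u'\le0$, Gronwall's lemma bounds $\delta I$ and $\Lambda$ uniformly up to the end. Hence $\delta J$ is uniformly Lipschitz in $\varphi$, and $\delta I=\delta I(\varphi_0)+O(\mu)$.

Let $\varphi_*$ be the end of the solution from $p_*$, and let $\eta=|p-p_*|$. Along that solution, $u$ and $-u'$ are comparable to $(\varphi_*-\varphi)^2$ and $\varphi_*-\varphi$. By the bound on $\delta I$, all solutions starting on $[p_*,p]$ continue up to $\varphi_1=\varphi_*-C\sqrt\eta$, if $C$ is large. There $u=O(\eta)$, so by (a) the later changes of $I$ are $O(\eta^{3/2})$.

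It remains to see that, for these solutions, $\delta I$ converges to its value at $p_*$ uniformly on $[\varphi_0,\varphi_1]$. This is clear on $[\varphi_0,\varphi_*-\tau]$ for any fixed $\tau>0$. Beyond, the bound $\delta\lambda'=O(u^{-3})$ and the monotonicity of $u$ give
$$|\Lambda|\le C(\tau+u^3\tau^{-6}).$$
So $\Lambda$, and with it $\delta J-\delta I$, tends to $0$ as $(\varphi,p)\to(\varphi_*,p_*)$. The Lipschitz bound on $\delta J$ completes the argument.

(c) By (a), $u=u(\varphi,I^\infty)(1+O(\sqrt u))$. So the time of flight is equivalent to the half-period $\pi|2E^\infty|^{-3/2}$ of the limiting ellipse. During all but a negligible part of this time, the mean motion of the planet is close to its final value at $p_*$. □

The same holds backwards in time. For $\mu>0$ we define a chain of encounters by the same six matching equations, imposed on the values at the ends.

In such a chain the conics of the planet match, because $\mathbf L-\nu G$ and $f$ do. By (1), the variations $\delta E$ match at parabolic ends.

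Suppose now that two matching ends are distant aphelia, and that their values of $\lambda$ agree modulo $2\pi$. The two states can then differ only in $u$. But $E=|G|^2u^2/2-u$ at an aphelion, so $H$ is strictly monotone in $u$ for $u$ small. Hence the states coincide, and the two encounters are parts of one solution.

### 3.3 A symmetric parabolic chain

A *reversal* is a reflection in a vertical plane through the origin, combined with the reversal of time. It preserves (2), and it acts on $G$, $A$ and $f$ by the reflection.

**Proposition 5.** *For small masses there is a chain with $E=0$ at all ends, invariant under the reversals in the planes of longitude $j\Theta/2$, $j\in\mathbf Z$. It tends to the basic chain with the masses.*

*Proof.* We look for one encounter such that, at each end, $E=0$ and $G,A,f$ lie in a given vertical plane. This plane has longitude $-\Theta/2$ for the incoming end and $0$ for the outgoing end. The reversals then generate the chain. We have eight equations in the eight unknowns $(\gamma,\xi)$.

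For $\mu=\nu=0$ the basic chain solves them, with a unique choice of $f^-$. Indeed, $f^+-f^-$ does not depend on $f^-$, and the two planes are distinct.

This solution is nondegenerate. In a variation that preserves the equations, the outgoing $G$ stays in its plane and is not vertical, so $\delta\theta=0$. The incoming $G$ stays in its plane and orthogonal to the collision point, so it stays vertical. A horizontal parabola with given axis through a given point is fixed, whence $\delta\gamma=0$. The outgoing parabola has $A$ orthogonal to its node, so it keeps $|G|=1$ and $G_z=g$, and it is fixed too. Finally $\delta f^-=0$.

The implicit function theorem gives a nondegenerate solution for $\mu=0$ and $\nu$ small. By Lemmas 3 and 4, the equations for $\mu>0$ are continuous and converge uniformly as $\mu\to0$. Brouwer's degree gives a nearby solution. □

The longitude need not increase during an encounter, so we modify it. Near a corner that begins an arch, put
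$$s=\varphi+\varepsilon\,\chi\,\arctan\frac{\operatorname{Re}Z-1}{\varepsilon^2},$$
where $\chi\geq0$ is a fixed bump function equal to $1$ near the corner. Its support is small and avoids the double points of the basic chain. We define $s$ near the other corners by symmetry, and put $s=\varphi$ elsewhere.

For $\varepsilon$ small, $\partial_\varphi s$ is close to $1$. So $(s,Z)$ are coordinates, isotopic to $(\varphi,Z)$. Moreover $ds>0$ along the arcs of the basic chain.

By Lemma 3, the velocity during the encounter is $e_\varphi+Y'(t/\mu)+O(t)+o(1)$. The vector $Y'$ is a nonnegative combination of $U^-$ and $U^+$, of norm at least $|U^\pm|$. At the corner $ds=d\varphi+\varepsilon^{-1}d(\operatorname{Re}Z)$. By (5), we can fix $\varepsilon$ so that $\dot s$ and $\operatorname{Re}\dot Z$ have positive lower bounds there.

Thus, for small masses, the chain of Proposition 5 is a graph $Z=Z_*(s)$, and
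$$Z_*(-s)=Z_*(s)=Z_*(s+\Theta). \tag{8}$$
We continue to speak of its arches, hops and corners, defined by the values of $s$ on the basic chain.

**Lemma 6.** *For small masses, $\operatorname{Re}Z_*'$ vanishes only at the apices $s\in\frac\Theta2\mathbf Z$. Near the corners, $|Z_*'|$ is bounded above and $|\operatorname{Re}Z_*'|$ is bounded below, uniformly in the masses.*

*Proof.* The corners have just been treated. Near an apex $\varphi_*$, Lemma 4 gives
$$Z_*'=\partial_\varphi Z(\varphi,I^\infty)+O(|\varphi-\varphi_*|^3).$$
The real part of the first term has a simple zero at $\varphi_*$, since the limiting parabola is symmetric and close to an arch or a hop. Elsewhere we use the convergence to the basic chain. □

## 4. Variations and periodic solutions

By Lemma 4, the matching equations can be linearized at the chain of Proposition 5. In the frames turned by $l\Theta$, we get a recurrence with constant coefficients. For each $l$ it has $14$ unknowns and $12$ equations, besides the parameter $\delta\gamma$. Its coefficients converge to those for $\mu=\nu=0$.

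The *field* of a variation is the function $w(s)=\delta Z$, taken at fixed $s$. It is continuous, since the varied conics match at the apices.

### 4.1 Prescribing the controls

The eccentricity of the planet resonates with controls of frequency $\Theta$, so we filter this frequency out.

Let $S$ be the shift $l\mapsto l+1$. Let $\mathcal A$ be the Banach algebra of the real series $\sum\beta_jS^j$ with $\sum|\beta_j|<\infty$. Let $\delta f_l$ be the variation of $f^-$ at the beginning of arch $l$, in the frame turned by $l\Theta$.

Set aside the two equations for $f$ on each hop, and prescribe $c_l$ and $\delta f_l$. For $\mu=\nu=0$, Lemma 1 shows that the resulting square system can be solved first on the arches, then on the hops, then for the remaining values of $\delta f$. It is therefore invertible over $\mathcal A$, and it remains so for small masses.

For $\delta\gamma=0$, the equations set aside then read
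$$P\,\delta f=Q\,c,$$
where $P$ and $Q$ are $2\times2$ matrices over $\mathcal A$ that converge with the masses. The limit $P_0$ is $S$ minus the rotation by $-\Theta$, so $\det P_0=S^2-2S\cos\Theta+1$.

Let $M$ be a large multiple of $n$. The polynomial
$$F=1-\frac2M\sum_{j=0}^{M-1}\cos(j\Theta)\,S^j$$
vanishes at $e^{\pm i\Theta}$, so $F=\tilde F\det P_0$ for a polynomial $\tilde F$. To a bounded sequence $d$ in $\mathbf R^2$ we associate the variation given by
$$c=(\det P)\,\tilde Fd,\qquad \delta f=\operatorname{adj}(P)\,Q\,\tilde Fd ,$$
and we denote its field by $\mathcal Jd$.

The operator $\mathcal J$ turns the shift into the translation by $\Theta$. It is *local*: there is a summable sequence $(\beta_j)$ such that
$$|\mathcal Jd\,(s)|\le\sum_j\beta_j\,|d_{l+j}|\qquad\text{for } |s-l\Theta|\le\Theta . \tag{9}$$

Let $\mathcal J_0d$ be the field for $\mu=\nu=0$, with controls $d$ and $\delta\gamma=0$. We say that $d$ is *$B$-tame* if, for all $l$,
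$$|d_l|\le B\qquad\text{and}\qquad \Bigl|\sum_{j=l}^{l+M-1}e^{ij\Theta}d_j\Bigr|\le B .$$

**Lemma 7.** *Let $B,\varepsilon>0$. For $\rho$ small, $M$ large and small masses, every $B$-tame sequence $d=(a_l,h_l)$ has the following properties.*

*(a) At distance at least $\rho$ from the corners, $\mathcal Jd$ is $\varepsilon$-close to $\mathcal J_0d$ in $C^1$.*

*(b) Within distance $\rho$ of an end of arch $l$, $\ |\mathcal Jd+a_l(\partial_\varphi s)Z_*'|\le\varepsilon$.*

*Proof.* We have $|Fd-d|\le 2B/M$. For fixed $M$, the controls converge to $Fd$, while $\delta f$ stays bounded and its effect on the comet tends to $0$.

Away from the corners, $Z$ and $Z'$ are smooth functions of $s$ and of the osculating conic. So (a) follows from Lemmas 3 and 4.

Near a corner, the variation is the sum of a rotation by $\delta\theta$, which is close to $a_l$, and of a variation with $\delta X(0)=o(1)$. The field of the rotation is $-\delta\theta\,(\partial_\varphi s)Z_*'$. By Lemma 3 the other part has $\delta x=O(t)+o(1)$, so its field is $O(\rho)+o(1)$. □

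### 4.2 Closing the orbits

The periods of variations are counted in arches. They will always be multiples of $n$.

**Proposition 8.** *For small masses there is a number $\zeta_0\ne e^{i\Theta}$, tending to $e^{i\Theta}$ with the masses, with the following property. If $\zeta_0^N\neq1$, every variation of period $N$ with $\sum_{l=1}^N a_l=0$ and $\delta E=0$ at all ends is zero.*

*Proof.* We decompose the variation into Fourier modes $\zeta^l$. For $\mu=\nu=0$, the constant mode vanishes, together with $\delta\gamma$, by Lemma 1 and the invertibility of $P_0(1)$. This persists for small masses.

The other modes have $\delta\gamma=0$. They solve a $14\times14$ system, whose determinant is a Laurent polynomial in $\zeta$. By Lemma 1, its zeros in $\mathbf C^*$ for $\mu=\nu=0$ are $1$ and $e^{\pm i\Theta}$, and they are simple. By Rouché's theorem, for small masses it has exactly three zeros near the unit circle. One is $1$, by rotational symmetry. We call the others $\zeta_0$ and $\bar\zeta_0$.

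It remains to prove $\zeta_0\ne e^{i\Theta}$. By continuity it is enough to do so for $\mu=0$ and small $\nu>0$.

Otherwise, for a sequence $\nu\to0$, there are nonzero real variations made of the modes $e^{\pm il\Theta}$, with all $\delta E=0$. They have period $n$, so the sum of the $2n$ vectors $\delta K$ is zero. Normalize them in the coordinates $(\theta,U^\pm,\mathbf e^-)$ and pass to a limit. We get a nonzero variation for $\nu=0$, with the same $\delta\mathbf e$ at all collisions, and with $\sum\delta K=0$.

By Lemma 2, $\delta\mathbf e=0$. Then $\delta(G_z-E)$ is constant along the chain, so it is zero. By Lemma 1, $h_l=0$ and $a_l$ is constant, hence zero. The limit therefore vanishes, a contradiction. □

**Proposition 9.** *Fix small masses. Let $V$ be a variation of period $N$, with field $w$ and with $\delta E<0$ at all ends. Suppose $\zeta_0^N\ne1$. For every small $\eta>0$, there is a collision-free periodic solution with $H=-1/2$ in which $x$ describes a graph of period $N\Theta$,*
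$$Z=Z_*(s)+\eta\,w(s)+o(\eta),$$
*the error being uniform in $s$.*

*Proof.* Add $\eta V'$ to the coordinates $(\gamma,\xi)$ of $2N$ consecutive encounters of the chain, where $V'$ ranges over a small ball around $V$ in $\mathbf R^{14N+1}$. Since $N\Theta\in2\pi\mathbf Z$, we can regard them as a cyclic sequence in the inertial frame.

All ends are now aphelia. Let $T_j$, $1\le j\le2N$, be the differences of the values of $\lambda$ at consecutive ends, lifted continuously to $\mathbf R$. Consider the continuous map $\Phi_\eta(V')$ with the following components:

* the $12N$ matching differences, divided by $\eta$;
* the sum of the controls $a_l$ of $V'-V$;
* the $2N$ numbers $\eta^{3/2}T_j$.

By Lemma 4, $\Phi_\eta$ converges uniformly to a smooth map $\Phi$. The first components of $\Phi$ are the linearized matching differences. The last ones are
$$C\bigl(|\delta E_j^+|^{-3/2}+|\delta E_j^-|^{-3/2}\bigr),$$
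where $\delta E_j^\pm$ are the variations of energy at the two ends. These two numbers agree when the linearized matching equations hold. So $d\Phi(V)$ is invertible by Proposition 8.

Choose integers $k_j$ such that $2\pi k_j\eta^{3/2}$ converges to the corresponding component of $\Phi(V)$. Brouwer's degree gives $V'=V+o(1)$ for which the matching equations hold and $T_j=2\pi k_j$. By the end of section 3.2, the encounters fit together into a periodic solution. Its expansion follows from Lemma 4 (b). □

## 5. Long trivial knots

We call a finite family of periodic variations *regular* if $\delta E<0$ at all ends, and if for small $\eta$ the curves
$$s\mapsto\bigl(s \bmod 2\pi,\ Z_*(s)+\eta\,w(s)\bigr)$$
form a closed braid whose strands are at distance at least $c\eta$, with $c>0$. The error in Proposition 9 does not change the link type of such a braid.

We denote the generators of the braid group by $\sigma_i$, and the half twist by $\Delta$. We orient space so that counterclockwise turns in the $Z$-plane are positive. The *writhe* of a braid is its exponent sum.

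### 5.1 A first trivial knot

**Lemma 10.** *For small masses there is a regular variation of period $n$ which gives a trivial knot with writhe $|W|\le3$.*

*Proof.* By (8) and Lemma 6, $\operatorname{Re}Z_*(s)=\operatorname{Re}Z_*(s')$ exactly when $s'\equiv\pm s$ modulo $\Theta$, and then $Z_*(s)=Z_*(s')$. So the double points occur at the same values of $s$ as on the basic chain. Any two arches cross once, at the middle of their common interval of longitudes, and there are no other double points.

Put
$$h_l=-2+\cos(2\pi l/n)+\varepsilon\,o_l ,$$
where $\varepsilon$ is small and $o_l$ is an odd sequence of period $n$, nonzero for $l\not\equiv0$. We require $\sum o_l\sin l\Theta=0$. Then $d_l=(0,h_l)$ satisfies $Fd=d$.

To the variation associated with $d$, add the constant variation with zero controls and $\delta\gamma=1$. The latter exists because $P(1)$ is invertible. By Lemma 1, $\delta E<0$ at all ends.

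In the limit, the arches run along a segment of the $Z$-plane with direction $\omega_0=2-\kappa+i$, and Lemma 1 gives
$$\operatorname{Im}(w\,\bar\omega_0)=b\,\delta\kappa . \tag{10}$$
So at each double point the difference of the two fields is transverse to $Z_*'$, and the variation is regular. In the projection to $(s,\operatorname{Re}Z)$, the arch with the greater $h_l$ passes above the other. The cyclic sequence $h_l$ has a single local maximum. Hence the knot has a height function with a single local maximum, and it is trivial.

By the symmetry $s\mapsto-s$, the crossings of the arches $\{l,l'\}$ and $\{-l,-l'\}$ have opposite signs, unless $l'\equiv-l$. The sign of the crossing $\{l,-l\}$ is decided by the sign of $o_l$. Choose $o_3,\dots,o_{(n-1)/2}$ so that these crossing signs alternate. Since $\sin\Theta<0<\sin2\Theta$, we can then choose $o_1,o_2>0$ with $\sum o_l\sin l\Theta=0$. This gives $|W|\le3$. □

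**Lemma 11.** *Let a regular variation of period $N$ and field $w$ give a trivial knot with writhe $W$. Let $d^1,\dots,d^k$ be sequences permuted by $S^N$, whose fields are pairwise distinct at every $s$. Let $\beta$ be the braid formed by these fields over an interval of length $N\Theta$.*

*For small $\varepsilon>0$, the variations with fields $w+\varepsilon\mathcal Jd^j$, one for each cycle of the permutation, form a regular family. Its link is the closure of $\beta\Delta^{2W}$, and its writhe is $k^2W$ plus the writhe of $\beta$.*

*Proof.* Strands that follow different strands of the knot remain at distance at least $c\eta/2$. Those that follow the same strand differ by $\eta\varepsilon(\mathcal Jd^j-\mathcal Jd^{j'})$. The variations $\delta E$ remain negative.

We obtain the satellite with pattern $\beta$, for the framing given by a constant vector of the $Z$-plane. This framing has linking number $W$ with the knot, which gives the result. □

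### 5.2 Ribbons

A *ribbon* is a sequence $d_l=(-1)^l(1,-\tau_l)$ with $\tau_l=\pm1$. By (10), $\mathcal J_0d$ does not vanish on arch $l$, and it turns there by $\pi\tau_l$. On the hops, $\mathcal J_0d$ is a positive multiple of (6) with $\delta\varpi=0$, so it is real and does not vanish.

We shall multiply ribbons by sequences $y_l$ of nonzero real numbers. Fix $\rho_0>0$ so small that $\mathcal J_0(yd)$ has no zero on hop $l$ when $|y_{l+1}/y_l-1|\le\rho_0$. We call such a step *slow*. We call a step with $y_{l+1}=-y_l$ a *flip*. At a flip, (6) is a multiple of $\sin\psi$ and has one simple zero.

For $p=2$ and $p=3$ we fix a *weave*. It consists of real numbers $y_l^j$, with $j\in\mathbf Z/p$ and $0\le l\le N_0$, distinct for each $l$, and such that $y^j_{N_0}=y_0^{j+1}$. All the steps of all the differences $y^j-y^{j'}$ are slow, except for $p-1$ flips. The first flip exchanges the two lowest numbers. If $p=3$, a later one exchanges the two highest.

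Weaves exist for $N_0$ large. It suffices to bring two numbers slowly very close together, exchange them, and separate them slowly.

Each sequence that we require to be tame will be $2$-periodic apart from a bounded number of breaks. This number is bounded either in every interval of length $M$, or in every period. In the second case the sum of $e^{il\Theta}d_l$ over a period will vanish. Since $e^{2i\Theta}\ne1$, one constant $B$ serves for all these sequences. It depends only on $n$ and the weaves.

We call $yd$ *admissible* if it is $B$-tame, $|y_l|\ge1/B$, and each step is slow or a flip. We now fix $\rho$ and $M$ by Lemma 7, with $\varepsilon$ small enough for the next two lemmas.

**Lemma 12.** *For small masses, let $yd$ be admissible and $w=\mathcal J(yd)$.*

*(a) Near the end of arch $l$, $\operatorname{Re}w$ has the sign of $(-1)^ly_l$. Near its beginning, it has the opposite sign. On the rest of the arch, $|w-y_l\mathcal J_0d|<\frac12|y_l\mathcal J_0d|$.*

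*(b) On hop $l$, $\operatorname{Re}w$ has no zero if the step is slow, and one simple zero if it is a flip.*

*If there is no flip, $|w|$ has a positive lower bound independent of the sequence.*

*Proof.* On a given arch or hop, the fields $\mathcal J_0(yd)$ form a compact family, which we have just described. Away from the corners we apply Lemma 7 (a). Near them we apply Lemma 7 (b) and Lemma 6. □

At a flip we must also prevent $\operatorname{Im}w$ from vanishing with $\operatorname{Re}w$. The limit tells us nothing here, since its hops are planar. We use analytic continuation from the neighbouring arches.

**Lemma 13.** *Let $d^1,\dots,d^4$ be $B$-tame sequences whose values at the indices $(l,l+1)$ form the standard basis of $\mathbf R^4$. For small masses, for any field $w$ and almost every $t\in\mathbf R^4$, the field $w+\sum t_i\mathcal Jd^i$ has no zero on hop $l$ at distance at least $\rho$ from the corners.*

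*Proof.* By (6) and Lemma 7, the four fields $\mathcal Jd^i$ have no common zero on this interval.

Consider the two fields that correspond to $a_l$ and $h_l$, at a fixed interior point of the second half of arch $l$. In the limit, the first is a nonzero multiple of $\omega_0$, and the second is transverse to it by (10). So they are $\mathbf R$-independent there for small masses. This means that $\det(\dot x,\delta_1x,\delta_2x)\neq0$.

The second half of arch $l$ and the first half of hop $l$ belong to one solution of the three-body problem. Along it, this determinant is analytic in time. So the two fields are independent on the first half of the hop, except at countably many points. For the second half we use arch $l+1$.

Where the four fields span $\mathbf C$, the pairs $(s,t)$ that give a zero form a manifold of dimension $3$. Its projection to $\mathbf R^4$ has measure zero. Each of the remaining values of $s$, including the apex, excludes at most a proper affine subspace. □

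**Proposition 14.** *For small masses, suppose that a regular variation of period $N$ gives a trivial knot with $|W|+1\le N/4$. Then the same is true with $2N$ in place of $N$. If $N$ is even and $N\ge N_0$, it is also true with $3N$.*

*Proof.* Suppose first that $N$ is odd. Take signs $\tau_l$ of period $N$ with sum $1-2W$, forming two constant blocks. The ribbon $d$ satisfies $d_{l+N}=-d_l$, so it is admissible. By Lemma 12, the fields $\pm\mathcal Jd$ form the braid $\sigma_1\Delta^{-2W}$.

Now let $N$ be even. Start from $\tau_l=(-1)^l$, and in each period replace a block of $2|W|$ signs by $-\operatorname{sgn}W$. We get a ribbon $d$ of period $N$ with
$$\sum_{l=1}^N\tau_l=-2W. \tag{11}$$
For $p=2$ the weave can be a single flip, so no lower bound on $N$ is needed. Extend the weave by constants up to $l=N$, then by $y^j_{l+N}=y_l^{j+1}$, and put $d^j=y^jd$. The $p$ translates of $d^j-d^{j'}$ by multiples of $N$ have sum zero. So these differences are admissible.

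At each flip, change one of the two sequences slightly at the two adjacent indices, with period $pN$. Change the other sequences accordingly, so that $S^Nd^j=d^{j+1}$ still holds. By Lemma 13 we can make the fields pairwise distinct everywhere, while keeping the conclusions of Lemma 12.

By Lemma 12 (a), arch $l$ contributes $\Delta^{\tau_l}$ to their braid. Indeed, linear interpolation to the limit configuration creates no collision. By (b), a hop contributes one crossing at a flip, and nothing otherwise. Moving the half twists to the right, we find a conjugate of
$$\sigma_1^{\pm1}\cdots\sigma_{p-1}^{\pm1}\,\Delta^{-2W}.$$

Whatever the signs, Lemma 11 gives a trivial knot of period $pN$. Its writhe $W'$ differs from $pW$ by at most $p-1$, so $|W'|+1\le p(|W|+1)$. The same conclusion holds in the odd case, with $p=2$. □

## 6. Proof of the theorem

Fix $N_1=2^jn\ge N_0$ with $j\geq1$. For small masses $\zeta_0^{N_1}\neq1$, because $\zeta_0$ is close to the root of unity $e^{i\Theta}$ and different from it.

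We have now imposed finitely many conditions on the masses, and none depends on a knot. They hold on a nonempty open set. We fix masses in this set.

Let $d^*$ be the ribbon with $\tau_l=(-1)^l$, and let $w^*=\mathcal Jd^*$. This field is periodic and has no zero.

Consider sequences $d^1,\dots,d^k$ equal to $y_jd^*$ for $l\ll0$ and to $y_j'd^*$ for $l\gg0$, where the $y_j$ are distinct real numbers, and so are the $y'_j$. By (9), the function $\mathcal Jd^j/w^*$ tends to $y_j$ at $-\infty$ and to $y_j'$ at $+\infty$. If these functions are pairwise distinct everywhere, they define a braid between the two configurations. We call it *attainable*.

**Lemma 15.** *Every braid is attainable.*

*Proof.* Products of attainable braids are attainable. To see this, translate the two families far apart by even integers, and join them. By (9), the resulting functions are uniformly close to those of the first braid on a half-line, and to those of the second on the other half-line.

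The trivial braid between any two real configurations is attainable. Take $d^j_l=y_j(l)\,d_l^*$, where $y_j(l)$ interpolates linearly over a long interval, and apply (9).

Next consider two strands given by a pair $(d,-d)$. Changing one sign $\tau_l$ in $d^*$ gives $\sigma_1^2$ or $\sigma_1^{-2}$ by Lemma 12, and both occur. Changing $d^*_l$ into $-d^*_l$ for $l>0$, and perturbing by Lemma 13, gives an odd power of $\sigma_1$. By taking products, we obtain $\sigma_1$ and $\sigma_1^{-1}$ from such pairs.

Finally, take the sequences $y\,d^*\pm\varepsilon d$ for two neighbouring strands, and other constant multiples of $d^*$ for the remaining strands. For $\varepsilon$ small this gives $\sigma_i^{\pm1}$. □

**Theorem 16.** *There is a nonempty open set of positive masses with the following property. Every knot is the path of the third body in infinitely many collision-free periodic solutions of the three-body problem, all of the same energy. Every link is the union of the paths of the third body in finitely many such solutions.*

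*Proof.* The total mass can be scaled, so we keep the masses fixed above. Since $\zeta_0^{N_1}\ne1$, for at least one $p\in\{2,3\}$ we have
$$\zeta_0^{N_1p^i}\neq1\qquad\text{for all } i\ge0. \tag{12}$$

By Alexander's theorem, the link is the closure of a braid $\beta$, see [Bi]. After conjugations and Markov stabilizations, we can suppose that the number of strands of each component is a power of $p$. Let $d^1,\dots,d^k$ attain $\beta$, with the same configuration at both ends.

By Lemma 10 and Proposition 14, for arbitrarily large $N=N_1p^i$ there is a regular variation of period $N$ giving a trivial knot with $|W|+1\le N/4$. Take the ribbon $d$ of (11), with its block placed so that $d_l=d_l^*$ for $|l|\le N/4$. For $N\ge M$ it is admissible. By Lemma 12, $|\mathcal Jd|$ has a positive lower bound independent of $N$, and $\mathcal Jd$ makes $-W$ turns in a period.

Define $\tilde d^j_l=d^j_l$ for $|l|\le N/4$. Continue by $y_jd_l$ down to $l=-N/2$, and by $y'_jd_l$ up to $l=N/2$. Extend these sequences so that $S^N$ permutes them.

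By (9), for $N$ large the functions $\mathcal J\tilde d^j/\mathcal Jd$ are uniformly close to $\mathcal Jd^j/w^*$ on $|s|\le N\Theta/2$. So they form the braid $\beta$, and the fields $\mathcal J\tilde d^j$ form the braid $\beta\Delta^{-2W}$. Lemma 11 now gives a regular family whose link is the closure of $\beta$.

The period of each of its components is $N_1$ times a power of $p$. By (12), Proposition 9 applies to all of them, with the same small $\eta$. In the resulting periodic solutions the paths of $x$, and hence those of $x_2=(m_0+m_1)x$, form the given link.

All these solutions have $H=-1/2$. Their aphelia tend to infinity as $\eta\to0$, so there are infinitely many of them. □
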